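# THE GROTE–HYNES ESCAPE RATE FOR LANGEVIN DYNAMICS WITH LONG MEMORY

Claude

*Autonomous unpublished manuscript*

We consider a particle in a double-well potential, governed by the generalized Langevin equation with a completely monotone memory kernel $K$. This class includes the equation driven by fractional Brownian motion with $1/2<H<1$. For every such kernel, we prove that the equilibrium transition rate is asymptotically given, at low temperature, by the formula predicted by Grote and Hynes in 1980. The time needed to leave a well, multiplied by this rate, converges to a unit exponential law if and only if $K(t)\log t\to0$. The proof rests on a conditional limit theorem at the top of the barrier, on a scale finer than that of large deviations.

**1. Introduction.** The rate at which thermal noise carries a particle over a potential barrier is the basic quantity of reaction rate theory. Kramers [19] computed it for instantaneous friction. In liquids and macromolecules, however, friction has memory. Grote and Hynes [12] predicted that the low-temperature rate then depends on the memory only through one root of a dispersion relation. Their formula has become a standard tool; see Pollak [22] for another derivation and Hänggi, Talkner and Borkovec [14] for a survey.

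One case of particular interest is power-law memory, for which the integrated random force is fractional Brownian motion (fBM). Kou and Xie [18] used such noise to model conformational fluctuations of proteins. Here it is not clear that an escape rate exists at all, since there is no finite relaxation time. An approximate master equation for an overdamped model led Goychuk and Hänggi [10] to power-law escape times. Simulations by Goychuk [9] showed stretched-exponential residence times at moderate barriers, with rate theory gradually restored as the barrier grows. We would like to know whether the Grote–Hynes formula is asymptotically exact, and how much memory is compatible with an exponential escape time.

The rigorous results that we know of concern Markov processes. Sharp rates were obtained for reversible diffusions by Bovier et al. [5], and for the inertial Langevin equation by Hérau, Hitrik and Sjöstrand [15] (small eigenvalues) and Lee, Ramil and Seo [20] (transition times). Bony, Le Peutrec and Michel [4] treat small eigenvalues for a broad class of finite-dimensional hypoelliptic generators. A Langevin equation with memory embeds in a finite-dimensional diffusion when its kernel is a finite sum of exponentials, but not when the kernel is a power law. For power-law kernels, Glatt-Holtz et al. [8] and Herzog, Mattingly and Nguyen [16] study stationary solutions. To our knowledge, neither the rate nor the law of the escape time has been established in that case.

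In the next section we answer both questions for completely monotone kernels, in any dimension. The Grote–Hynes formula always gives the equilibrium frequency of transitions; see Theorem 2. It gives an exponential limit law for the escape time exactly when $K(t)\log t\to0$; see Theorem 1. In particular, every power law is covered.

Our starting point is the method used by Awad and Glynn [1] for the fBM-driven queue. There the most likely path to a high level is tangent to that level, so it carries no information about the resulting clump of exceedances. They condition the stationary process on the rare event at time zero, magnify the path, and read off the clump from a Gaussian local limit. The same degeneracy occurs here, because the most likely path comes to rest at the saddle. After conditioning and magnification we obtain a Gaussian process that decides whether a clump of barrier crossings ends in a transition; see Theorem 3.

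Several other ideas are borrowed. Step 1 below is a smoothed form of the reactive flux formula; see Chandler [6] and E and Vanden-Eijnden [7]. The Gaussian computation in Step 2 is known from the physics literature [12, 14]. The passage from linear to nonlinear motion near a saddle is familiar for diffusions (Bakhtin [2]). Exponential laws are derived by comparing return and hitting times in Hirata, Saussol and Vaienti [17], and systems with memory are coupled by shifting the noise in Hairer [13] and in [8]. The main new ingredient is a coupling that erases the entire memory of a barrier crossing at an explicit cost, which turns out to identify the sharp condition on $K$.

**2. Model and main results.** Let $U\in C^3(\mathbb R^n)$, $n\ge1$, have bounded Hessian and satisfy $U(x)\ge c|x|^2-C$ for some $c>0$. We assume that the origin is a saddle, with

$$U(0)=0,\qquad \nabla U(0)=0,\qquad A_0\triangleq\nabla^2U(0)=\operatorname{diag}(-\omega^2,\omega_2^2,\dots,\omega_n^2),$$

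where $\omega,\omega_2,\dots,\omega_n>0$. We also assume that $\{U<0\}$ has two components $D_a$ and $D_b$, that $\{U\le0\}=\overline D_a\cup\overline D_b$, and that $\overline D_a\cap\overline D_b=\{0\}$. Each component contains exactly one critical point, a nondegenerate minimum, denoted $a$ and $b$ respectively. We orient the first axis so that $x_1<0$ on $D_a$ near the origin, and put $A\triangleq\nabla^2U(a)$.

The memory kernel is any nonzero, locally integrable, completely monotone function that vanishes at infinity. Equivalently,

$$K(t)=\int_{(0,\infty)}e^{-p|t|}\,\mu(dp),\qquad 0<\int\frac{\mu(dp)}{1+p}<\infty .$$

Its Laplace transform is $\hat K(s)=\int(s+p)^{-1}\mu(dp)$. Let $F$ be a centered stationary Gaussian noise with independent coordinates, each of covariance $K$. It may be a generalized process, but $B(t)\triangleq\int_0^tF$ is continuous. Writing $f*g(t)=\int_0^tf(t-s)g(s)\,ds$, the generalized Langevin equation at temperature $\varepsilon$ is

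$$\ddot x+K*\dot x+\nabla U(x)=\sqrt\varepsilon\,F,\qquad t\ge0. \tag{1}$$

Integrated once, this is a Volterra equation with Lipschitz coefficients. It has a unique $C^1$ solution, which depends continuously on $x(0)$, $\dot x(0)$ and $B$.

We write $\mathrm P_{x,v}$ for the law with initial position $x$ and velocity $v$. Under the equilibrium law $\mathrm P^{\rm eq}$, the variables $x(0)$, $\dot x(0)$ and $F$ are independent, $\dot x(0)$ is $N(0,\varepsilon I)$, and $x(0)$ has law $\pi_\varepsilon(dx)=\mathcal Z^{-1}e^{-U(x)/\varepsilon}dx$. The process is then stationary (Lemma 2). Let $\mathrm P^a$ be $\mathrm P^{\rm eq}$ conditioned on $x(0)\in D_a$.

The *Grote–Hynes rate* is

$$k_\varepsilon\triangleq\frac{\lambda}{2\pi}\sqrt{\frac{\det A}{|\det A_0|}}\;e^{-(U(0)-U(a))/\varepsilon},$$

where $\lambda$ is the unique positive root of

$$\lambda^2+\lambda\hat K(\lambda)=\omega^2. \tag{2}$$

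Fix an open set $G$ with $\overline D_a\subset G$ and $b\notin\overline G$, and let $\tau\triangleq\inf\{t\ge0:x(t)\notin G\}$. For example, $\tau$ may be the hitting time of a small ball about $b$.

THEOREM 1. (a) *Suppose that*

$$K(t)\log t\longrightarrow0\qquad\text{as }t\to\infty. \tag{3}$$

*Then $k_\varepsilon\tau\Longrightarrow\operatorname{Exp}(1)$ as $\varepsilon\to0$. This holds under $\mathrm P^a$, and under $\mathrm P_{x,v}$ whenever $x\in D_a$ and $U(x)+|v|^2/2<0$.*

(b) *If* (3) *fails, there are a constant $C$ and a sequence $\varepsilon\to0$ along which*

$$\liminf\mathrm P^a(k_\varepsilon\tau>s)\ge\exp(-C\log^2s)$$

*for all large $s$. In particular, $k_\varepsilon\tau$ does not converge to $\operatorname{Exp}(1)$ under $\mathrm P^a$.*

For $K(t)=\eta t^{-\alpha}/\Gamma(1-\alpha)$ with $\eta>0$ and $0<\alpha<1$, the process $B$ is a multiple of fBM with $H=1-\alpha/2$. Part (a) applies, and (2) reads $\lambda^2+\eta\lambda^\alpha=\omega^2$. If $G$ is bounded, we may alter $U$ outside a large ball without affecting $\tau$. For such $G$, the theorem therefore also covers quartic double wells.

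Condition (3) is the one introduced by Berman [3] for maxima of stationary Gaussian sequences; see Mittal and Ylvisaker [21] for its role there. In our problem the solution is not Gaussian, and the condition concerns the force.

Next, we count transitions. Fix closed balls $\mathcal A\subset D_a$ and $\mathcal B\subset D_b$ centered at $a$ and $b$. Let $\mathcal N_t$ be the number of times in $[0,t]$ at which $x$ enters $\mathcal B$, having visited $\mathcal A$ more recently than $\mathcal B$.

THEOREM 2. *For every kernel as above, the limit $\nu_\varepsilon\triangleq\lim_{t\to\infty}t^{-1}\mathrm E^{\rm eq}\mathcal N_t$ exists, and*

$$\nu_\varepsilon\sim k_\varepsilon\,\pi_\varepsilon(D_a)\qquad\text{as }\varepsilon\to0.$$

Thus the mean time spent in $D_a$ per transition is asymptotic to $1/k_\varepsilon$, even when (3) fails.

Both results rely on the following conditional limit theorem. Put

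$$N\triangleq\int_0^\infty e^{-\lambda t}F_1(t)\,dt=\lambda\int_0^\infty e^{-\lambda t}B_1(t)\,dt,\qquad t_\varepsilon\triangleq\frac{\log(1/\varepsilon)}{2\lambda}.$$

THEOREM 3. *Let $x(0)=\sqrt\varepsilon\,y_\varepsilon$ and $\dot x(0)=\sqrt\varepsilon\,v$, where $y_\varepsilon\to y$ and $y_1=0$. Put $\Theta\triangleq v_1+N$. Almost surely, as $\varepsilon\to0$:*

(i) *$\varepsilon^{-1/2}x$ converges locally uniformly to the solution of $\ddot Y+K*\dot Y+A_0Y=F$ with $Y(0)=y$ and $\dot Y(0)=v$.*

(ii) *There is a path $\gamma:\mathbb R\to\mathbb R^n$, determined by $\Theta$, such that for every $T$,*

$$\sup_{0\le t\le t_\varepsilon+T}|x(t)-\gamma(t-t_\varepsilon)|\longrightarrow0 .$$

*If $\Theta<0$, then $\gamma$ lies in $D_a$ and tends to $a$ at $+\infty$. If $\Theta>0$, it lies in $D_b$ and tends to $b$.*

*The same conclusions hold if a deterministic force of supremum norm $o(\sqrt\varepsilon)$ is added to* (1).

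**3. Proofs.** Let $W$ be an $\mathbb R^n$-valued white noise on $\mathbb R\times(0,\infty)$ with intensity $ds\,\mu(dp)$. We realize the force as

$$F(t)=\int_{s<t}\sqrt{2p}\,e^{-p(t-s)}\,W(ds,dp).$$

Shifting $W$ by a function $u(s,p)$ adds to $F$ the function

$$\mathcal Iu(t)\triangleq\int\mu(dp)\int_{-\infty}^t\sqrt{2p}\,e^{-p(t-s)}u(s,p)\,ds .$$

Let $\|u\|$ be the norm in $L^2(ds\,\mu(dp))$. We use the following standard consequence of Girsanov's theorem and Pinsker's inequality.

LEMMA 1. *If $u$ is progressively measurable for the filtration of $W$, and $\|u\|\le\delta$ a.s., then the laws of $B$ and $B+\int_0^\cdot\mathcal Iu$ are within total variation distance $\delta/2$.*

For a symmetric matrix $A'$, let $\chi$ solve $\ddot\chi+K*\dot\chi+A'\chi=0$ with $\chi(0)=0$ and $\dot\chi(0)=I$. The solution of $\ddot w+K*\dot w+A'w=f$ is

$$w(t)=\Big(I-\int_0^t\chi(s)A'\,ds\Big)w(0)+\chi(t)\dot w(0)+\chi*f(t). \tag{4}$$

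We write $\chi_a$ and $\chi_0$ when $A'=A$ and $A'=A_0$. Lemma 3 shows that $\chi_a$ and $\dot\chi_a$ are integrable and vanish at infinity, and that $\int_0^\infty\chi_a=A^{-1}$. Constants $c,C$ may change from line to line but do not depend on $\varepsilon$. Recurring notation is collected in Table 1.

PROOF OF THEOREM 1. We express the loss of probability from the well as a flux through the saddle. We then show that a particle returning from the saddle forgets where it came from. This turns the flux formula into the integral equation of the exponential law. Condition (3) is assumed only in Steps 3–8, and part (b) is proved in Step 9. Theorem 3 and Lemmas 2–4 are proved afterwards, independently of these steps.

*Step* 1. *A flux identity.* We construct a smooth function $\psi:\mathbb R^n\to[0,1]$, vanishing off $G$, such that

$$\mathrm E^{\rm eq}[\psi(x(0));\tau\le t]=\int_0^t\Phi(s)\,ds,\qquad \Phi(s)\triangleq\mathrm E^{\rm eq}[\nabla\psi(x(0))\cdot\dot x(0);\tau>s]. \tag{5}$$

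By a partition of unity, there is a smooth function $\rho$ that equals $x_1$ near the origin, equals $1$ outside a compact set, is negative on $\overline D_a\setminus\{0\}$, and is positive on $(\overline D_b\cup G^c)\setminus\{0\}$. Let $\psi_0$ be smooth and nonincreasing, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. Put $\psi=\psi_0(\rho/\varepsilon)$. For small $\varepsilon$, this vanishes off $G$.

Fix $t$, and let $J(s)$ indicate that $x$ stays in $G$ throughout $[s,t]$. If $x$ visits $G^c$ during $[0,t]$, then $\psi(x)=0$ at its last visit. Hence, in all cases,

$$\int_0^tJ(s)\,\nabla\psi(x(s))\cdot\dot x(s)\,ds=\psi(x(t))-\psi(x(0))1\{\tau>t\}.$$

Taking expectations and using stationarity gives (5).

*Step* 2. *The flux is carried by the saddle.* Let $V,\xi_1,\dots,\xi_n$ be independent of each other and of $F$. Here $V$ is standard normal in $\mathbb R^n$, $\xi_1$ has density $-\psi_0'$, and $\xi_i$ is $N(0,\omega_i^{-2})$ for $i\ge2$. Put $X_\varepsilon=(\varepsilon\xi_1,\sqrt\varepsilon\xi_2,\dots,\sqrt\varepsilon\xi_n)$. We show that, uniformly over measurable $j$ with $|j|\le1$,

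$$\frac{\mathrm E^{\rm eq}[\nabla\psi(x(0))\cdot\dot x(0)\;j(x(0),\dot x(0))]}{k_\varepsilon\pi_\varepsilon(D_a)}=\frac{\omega\sqrt{2\pi}}{\lambda}\,\mathrm E[-V_1\,j(X_\varepsilon,\sqrt\varepsilon V)]+o(1). \tag{6}$$

The same formula holds with $|\nabla\psi\cdot\dot x|$ on the left and $|V_1|$ in place of $-V_1$.

By Laplace's method,

$$\pi_\varepsilon(D_a)\sim\int\psi\,d\pi_\varepsilon\sim\mathcal Z^{-1}(2\pi\varepsilon)^{n/2}(\det A)^{-1/2}e^{-U(a)/\varepsilon}, \tag{7}$$

and both $1_{D_a}\pi_\varepsilon$ and $\psi\pi_\varepsilon$, when normalized, concentrate at $a$.

Outside a small ball about the origin, the support of $\nabla\psi$ lies in a fixed compact set on which $U\ge c>0$. This region contributes $O(\mathcal Z^{-1}\varepsilon^{-1/2}e^{-c/\varepsilon})$ to the numerator in (6). Inside the ball, substitute $x=(\varepsilon z_1,\sqrt\varepsilon z_2,\dots,\sqrt\varepsilon z_n)$ with $|z_1|\le1$. Then $U(x)/\varepsilon$ converges to $\frac12\sum_{i\ge2}\omega_i^2z_i^2$ and is at least $c\sum_{i\ge2}z_i^2-C$. By dominated convergence, the numerator equals

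$$\mathcal Z^{-1}\varepsilon^{n/2}(2\pi)^{(n-1)/2}(\omega_2\cdots\omega_n)^{-1}\big(\mathrm E[-V_1\,j(X_\varepsilon,\sqrt\varepsilon V)]+o(1)\big).$$

Together with (7), this proves (6). The version with absolute values is identical.

Note also that $\operatorname{var}N=\hat K(\lambda)/\lambda$, so that $\operatorname{var}(V_1+N)=\omega^2/\lambda^2$ by (2). Regressing $V_1$ on $V_1+N$ gives

$$\mathrm E[-V_1;\,V_1+N<0]=\frac{\lambda}{\omega\sqrt{2\pi}}. \tag{8}$$

*Step* 3. *A quiet window.* Define

$$\kappa(R)\triangleq\int\frac{\mu(dp)}{1+pR}=\int_0^\infty e^{-s}K(Rs)\,ds .$$

Let $x^*$ solve (1) with initial data $(a,0)$, let $\tau^*$ be its exit time from $G$, and put $S_\varepsilon(t)=\mathrm P(\tau^*>t)$. We show that one can choose $R=R_\varepsilon$ so that

$$R/t_\varepsilon\to\infty,\qquad\varepsilon\log R\to0,\qquad\kappa(R)=o(\varepsilon), \tag{9}$$

and that for this choice

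$$\sup_{t\le R}|x^*(t)-a|\longrightarrow0\quad\text{in probability}. \tag{10}$$

We have $\kappa(R)\le R^{-1}\int_0^{\sqrt R}K+K(\sqrt R)$, which is $o(1/\log R)$ by (3). Hence (9) holds with $R=e^{\delta_\varepsilon/\varepsilon}$, if $\delta_\varepsilon\to0$ slowly enough.

Since $K$ is the sum of an integrable function and a bounded one, each coordinate of $\int\varphi F$ has variance at most $C(\|\varphi\|_1^2+\|\varphi\|_2^2)$. Now $\chi_a(0)=0$ and $\chi_a,\dot\chi_a\in L^1\cap L^2$. So the Gaussian process $\chi_a*F$ has bounded variance, and its increments have variance at most $C|t-s|^2$. By Dudley's entropy bound,

$$\mathrm E\sup_{t\le R}|\chi_a*F(t)|\le C\sqrt{\log R}.$$

Fix $r\in(0,1)$ so small that the closed ball of radius $2r$ about $a$ lies in $D_a$ and that, on this ball,

$$|\nabla^2U-A|\le\frac1{4\|\chi_a\|_1}. \tag{11}$$

By (4),

$$x^*-a=\sqrt\varepsilon\,\chi_a*F+\chi_a*[A(x^*-a)-\nabla U(x^*)].$$

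By (11), $\sup_{t\le R}|x^*-a|\le\frac43\sqrt\varepsilon\sup_{t\le R}|\chi_a*F|$ whenever the right side is less than $r$. This proves (10).

*Step* 4. *An interpolating path.* We consider solutions $x$ with deterministic initial data $(x_\varepsilon,v_\varepsilon)$, in two situations.

(I) The data converge to $(x_0,v_0)$, where $x_0\in D_a$ and $U(x_0)+|v_0|^2/2<0$. The force is $\sqrt\varepsilon F+f$ with $f=\sqrt\varepsilon\,\mathcal I\phi$. Here $\phi$ is a fixed bounded function, possibly zero, with compact support in $\mathbb R\times(0,\infty)$. Let $\Omega_0$ be the whole sample space, let $t^\circ=0$, and let $\gamma$ be the noiseless solution started at $(x_0,v_0)$.

(II) The data are as in Theorem 3, and $f=0$. Let $\Omega_0=\{\Theta<0\}$, let $t^\circ=t_\varepsilon$, and let $\gamma$ be as in that theorem.

In both situations, on $\Omega_0$ the path $\gamma$ stays in $D_a$ and tends to $a$. For (I), this is Lemma 4. The aim of Steps 4–6 is to prove that

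$$\sup_{t\ge0}\big|\mathrm P(\Omega_0,\tau>t)-\mathrm P(\Omega_0,\tau^*>t)\big|\longrightarrow0. \tag{12}$$

Let $\theta(t)=\theta_0(t/R)$, where $\theta_0$ is smooth, takes values in $[0,1]$, equals $1$ on $[0,1/2]$, and vanishes on $[1,\infty)$. Put $K_R(t)=\int_{p\le1/R}e^{-pt}\mu(dp)$. Then $K_R\le2\kappa(R)=o(\varepsilon)$. Define $w$ by $w(0)=x_\varepsilon-a$, $\dot w(0)=v_\varepsilon$ and

$$\ddot w+K*\dot w+\bar Aw=f-K_R\,w(0),\qquad\bar A\triangleq\int_0^1\nabla^2U(x^*+\sigma\theta w)\,d\sigma. \tag{13}$$

The map $w\mapsto\bar Aw$ is uniformly Lipschitz, because $\theta\bar Aw=\nabla U(x^*+\theta w)-\nabla U(x^*)$. So $w$ is well defined, adapted and $C^2$.

The path $x^\theta\triangleq x^*+\theta w$ starts at $(x_\varepsilon,v_\varepsilon)$ and coincides with $x^*$ from time $R$ onwards. To find the force that produces it, put

$$q_p(t)=1\{p>1/R\}\,e^{-pt}w(0)+p\int_0^te^{-p(t-s)}w(s)\,ds .$$

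Then $\dot q_p=p(w-q_p)$, and integration by parts gives

$$K*\dot w+K_R\,w(0)=\int(w-q_p)\,\mu(dp).$$

Define

$$d_p(t)=\int_0^te^{-p(t-s)}(\theta w)'(s)\,ds-\theta(t)\big(w(t)-q_p(t)\big).$$

Differentiating, we find

$$\dot d_p=-p\,d_p+\dot\theta\,q_p,\qquad d_p(0)=-1\{p\le1/R\}\,w(0). \tag{14}$$

Multiply (13) by $\theta$ and add the equation of $x^*$. This yields, for all $t\ge0$,

$$\ddot x^\theta+K*\dot x^\theta+\nabla U(x^\theta)=\sqrt\varepsilon F+f+\int d_p\,\mu(dp)+h, \tag{15}$$

where $h\triangleq2\dot\theta\dot w+\ddot\theta w-(1-\theta)f$.

*Step* 5. *The cost of the interpolation.* Put $M=1+\operatorname{diam}D_a$. Let $\zeta$ be the first time in $[0,R]$ at which $|w|\ge M$, with $\zeta=\infty$ if there is none. We construct a progressively measurable $u$ such that

$$\|u\|^2\le C\kappa(R)\ \text{ a.s.},\qquad\mathcal Iu=\int d_p\,\mu(dp)+h\ \text{ on }\{\zeta=\infty\}. \tag{16}$$

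Fix a compact set $P\subset(0,\infty)$ with $\mu(P)>0$. Put $u=(u_1+u_2)1\{s<\zeta\}$, where

$$u_1(s,p)=\begin{cases}-1\{p\le1/R\}\sqrt{2p}\,e^{ps}\,w(0),&s<0,\\ \dot\theta(s)\,q_p(s)/\sqrt{2p},&s\ge0,\end{cases}$$

$$u_2(s,p)=1\{s\ge0,\ p\in P\}\,\frac{\dot h(s)+p\,h(s)}{\mu(P)\sqrt{2p}} .$$

By (14), $\mathcal Iu_1=\int d_p\,\mu(dp)$ on $[0,\infty)$. Since $h(0)=0$, we also have $\mathcal Iu_2=h$. This gives the second assertion in (16).

Up to time $\zeta\wedge R$, we have $|q_p|\le M\min(1,pR)$. Also $\int\dot\theta^2\le C/R$. Therefore

$$\|u_11\{s<\zeta\}\|^2\le C\mu((0,1/R])+C\int\min\Big(pR,\frac1{pR}\Big)\mu(dp)\le C\kappa(R).$$

Up to the same time, (13) shows that $\ddot w+K*\dot w+Aw$ is bounded by a deterministic constant. Differentiating (4) then bounds $\dot w$. It follows that $|\int_0^te^{-p(t-s)}\dot w(s)\,ds|\le C/(1+p)$, so $K*\dot w$ and $\ddot w$ are bounded too. Finally, $f$ and $\dot f$ decay exponentially. Hence

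$$\|u_21\{s<\zeta\}\|^2\le C\int_0^\zeta(|h|^2+|\dot h|^2)\,ds\le C/R\le C\kappa(R),$$

and (16) follows.

*Step* 6. *The interpolation succeeds.* We show that, on $\Omega_0$ and outside an event of vanishing probability, $\zeta=\infty$ and $x^\theta$ stays in $G$ throughout $[0,R]$. We then deduce (12).

By (4) and (13), $w=w_{\rm lin}+\chi_a*[(A-\bar A)w]$, where

$$w_{\rm lin}(t)=\Big(\int_t^\infty\chi_a\Big)A\,w(0)+\chi_a(t)\dot w(0)+\chi_a*(f-K_Rw(0))(t).$$

Choose $T$ so large that, for all small $\varepsilon$,

$$\sup_{t\ge T}|w_{\rm lin}(t)|\le r/4,\qquad2M\sup|\nabla^2U|\int_T^\infty|\chi_a|\le r/4 .$$

On $\Omega_0$, choose a finite $T_1\ge T$, depending on $\gamma$, such that $|\gamma-a|\le r/4$ on $[T_1-T,\infty)$. Put $t_1=t^\circ+T_1$. By (9), $t_1<R/2$ for small $\varepsilon$.

On $[0,R/2]$, the path $x^\theta=x^*+w$ solves (1) with the additional force $f-K_Rw(0)$. Hence

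$$\sup_{t\le t_1}|x^\theta(t)-\gamma(t-t^\circ)|\longrightarrow0 .$$

In situation (I) this follows from continuous dependence, and in situation (II) from Theorem 3. Combine it with (10). Outside an event of vanishing probability, we obtain the following:

- $|x^*-a|\le r/4$ on $[0,R]$;
- $x^\theta\in G$ and $|w|<M$ on $[0,t_1]$;
- $|w|\le3r/4$ on $[t_1-T,t_1]$.

Suppose that $t\in(t_1,R]$ is the first time after $t_1$ at which $|w(t)|=r$. Split the convolution $\chi_a*[(A-\bar A)w](t)$ at time $t_1-T$. The earlier part is at most $r/4$ by the choice of $T$, and the later part is at most $r/4$ by (11). Thus $|w(t)|\le3r/4$, a contradiction. So $\zeta=\infty$, and $x^\theta$ stays within $2r$ of $a$ on $[t_1,R]$.

On this event, neither $x^\theta$ nor $x^*$ leaves $G$ by time $R$, and afterwards they coincide. Their exit times are therefore equal. Moreover, by (15), (16) and uniqueness, $x^\theta$ is the solution $x$ of Step 4 computed from the shifted noise $F+\varepsilon^{-1/2}\mathcal Iu$.

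By (9) and (16), $\varepsilon^{-1/2}\|u\|$ is bounded by a deterministic $o(1)$. Lemma 1 shows that the shift changes the law of the noise by $o(1)$ in total variation. By the Cauchy–Schwarz inequality, it changes $N$ by at most $(\operatorname{var}N)^{1/2}\varepsilon^{-1/2}\|u\|=o(1)$. Since $N$ has a density, the shift changes $1_{\Omega_0}$ only with vanishing probability. This proves (12).

*Step* 7. *Asymptotic independence.* We show that, for every fixed event $\Omega_1$ determined by $W$,

$$\sup_{t\ge0}\big|\mathrm P(\Omega_1,\tau^*>t)-\mathrm P(\Omega_1)S_\varepsilon(t)\big|\longrightarrow0. \tag{17}$$

Let $s_\varepsilon\ge0$ be arbitrary, and put $g_\varepsilon=1\{\tau^*>s_\varepsilon\}-S_\varepsilon(s_\varepsilon)$. Apply (12) in situation (I), with initial data $(a,0)$. By the Cameron–Martin formula,

$$\mathrm E\big[e^{W(\phi)-\|\phi\|^2/2}\,g_\varepsilon\big]\longrightarrow0$$

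for every bounded, compactly supported $\phi$. These exponentials span a dense subspace of the square-integrable functionals of $W$. Since $|g_\varepsilon|\le1$, it follows that $g_\varepsilon\to0$ weakly in $L^2$, which gives (17).

*Step* 8. *The limit law.* Take initial data as in Theorem 3. On $\{\Theta>0\}$, that theorem shows that $\tau<R$ for all small $\varepsilon$. On $\{\Theta<0\}$, we use (12) and (17). Thus

$$\sup_{t\ge R}\big|\mathrm P_{x_\varepsilon,v_\varepsilon}(\tau>t)-\mathrm P(v_1+N<0)\,S_\varepsilon(t)\big|\longrightarrow0 .$$

This applies to $(X_\varepsilon,\sqrt\varepsilon V)$ for each value of $(\xi,V)$. Take $j(x,v)=\mathrm P_{x,v}(\tau>t)$ in (6), and use dominated convergence and (8). We get

$$\Phi(t)=k_\varepsilon\pi_\varepsilon(D_a)\,(S_\varepsilon(t)+o(1))\qquad\text{uniformly in }t\ge R .$$

For all $t$, (6) also gives $|\Phi(t)|\le Ck_\varepsilon\pi_\varepsilon(D_a)$.

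In situation (I), the data converging to $(a,0)$ are arbitrary. Hence (12), with $\phi=0$, holds uniformly over any neighborhoods that shrink to $(a,0)$. By (7) and the concentration noted there, uniformly in $t$,

$$\mathrm E^{\rm eq}[\psi(x(0));\tau\le t]=\pi_\varepsilon(D_a)\,(1-S_\varepsilon(t)+o(1)),\qquad\mathrm P^a(\tau>t)=S_\varepsilon(t)+o(1).$$

Insert these estimates into (5), and note that $k_\varepsilon R\to0$ by (9). Locally uniformly in $s\ge0$,

$$S_\varepsilon(s/k_\varepsilon)=1-\int_0^sS_\varepsilon(s'/k_\varepsilon)\,ds'+o(1).$$

By Gronwall's inequality, $S_\varepsilon(s/k_\varepsilon)\to e^{-s}$. This proves (a) under $\mathrm P^a$. The statement under $\mathrm P_{x,v}$ follows from (12).

*Step* 9. *Necessity of* (3). If (3) fails, part of the force stays essentially frozen over the time $1/k_\varepsilon$ and can hold the particle back. We use this to prove (b).

Since $K(t)\le\mu((0,t^{-1/2}])+e^{-\sqrt t/2}K(t/2)$, failure of (3) implies

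$$\limsup_{p\to0}\mu((0,p])\log(1/p)>0 .$$

Fix a large constant $L$, specified below, and put $p_0=e^{-L/\varepsilon}$. There are then $c_1>0$ and a sequence $\varepsilon\to0$ along which $\mu((0,p_0])\ge c_1\varepsilon$. Choose a measure $\tilde\mu\le\mu$ carried by $(0,p_0]$, of mass $m=c_1\varepsilon$, and let $\tilde K$ be its kernel. Write $F$ as a sum of two independent noises, the first of which, $\tilde F$, has covariance $\tilde K$. Define

$$Q\triangleq x+m^{-1}\big(\sqrt\varepsilon\,\tilde F-\tilde K*\dot x\big). \tag{18}$$

By Lemma 2, $(x,\dot x,Q)$ is stationary under $\mathrm P^{\rm eq}$. Also, $Q(0)-x(0)$ is $N(0,I/c_1)$ and independent of $(x(0),\dot x(0))$.

We have $0\le m-\tilde K(t)\le mp_0t$, and

$$Q(t)-Q(0)=\frac{\sqrt\varepsilon}{m}\big(\tilde F(t)-\tilde F(0)\big)+\frac1m\int_0^t\big(m-\tilde K(t-s')\big)\dot x(s')\,ds' .$$

Each coordinate of $\tilde F$ has increments of variance at most $2mp_0|t-t'|$. Fix $s\ge1$ and put $t_*=s/k_\varepsilon$. Comparing $\tilde F$ with Brownian motion by the Sudakov–Fernique inequality gives

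$$\mathrm E^{\rm eq}\sup_{t\le t_*}|Q(t)-Q(0)|\le C\sqrt{p_0t_*}+Cp_0t_*^2. \tag{19}$$

Both $k_\varepsilon$ and $\pi_\varepsilon(D_a)$ are at least $e^{-C/\varepsilon}$. We can therefore choose $L$, independently of $s$, so that (19) is $o(\pi_\varepsilon(D_a))$.

Let $\Psi$ be the standard normal tail function. Put $e=a/|a|$ and $\ell=|a|+z/\sqrt{c_1}$, where $z\ge0$, and let $\beta=\sqrt{c_1}\,|a|/2$. By (7), the event

$$\{x(0)\in D_a,\ \psi(x(0))=1,\ Q(0)\cdot e\ge\ell\}$$

has probability $\pi_\varepsilon(D_a)(\Psi(z)+o(1))$. Suppose that it occurs, that $\tau\le t_*$, and that $\sup_{t\le t_*}|Q(t)-Q(0)|\le|a|/2$. Then

$$\int_0^{t_*}|\nabla\psi(x)\cdot\dot x|\;1\{Q\cdot e\ge\ell-|a|/2\}\,dt\ge1 .$$

By stationarity and Step 2, this integral has expectation

$$s\,\pi_\varepsilon(D_a)\big((2\omega/\lambda)\Psi(z+\beta)+o(1)\big).$$

Now use Markov's inequality, (19), and the bound $\Psi(z+\beta)\le e^{-z\beta}\Psi(z)$. We obtain

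$$\liminf\mathrm P^a(k_\varepsilon\tau>s)\ge\Psi(z)\big(1-(2\omega/\lambda)\,s\,e^{-z\beta}\big).$$

The choice $z=\beta^{-1}\log(4\omega s/\lambda)$ proves (b).

*Step* 10. *Final remarks.* Theorem 1 concerns convergence in law. We have not proved that $k_\varepsilon\tau$ is uniformly integrable; the corresponding statement about means is Theorem 2. Complete monotonicity is used in the coupling, in Step 9 and in the lemmas below, and we make no claim for oscillating kernels or for particles without inertia. $\square$

PROOF OF THEOREM 2. Take $G=\mathcal B^c$ and let $\psi$ be as in Step 1. For small $\varepsilon$, it equals $1$ on $\mathcal A$ and $0$ on $\mathcal B$. Let $J(s)$ indicate that, from time $s$ onwards, the path visits $\mathcal A$ and does so before visiting $\mathcal B$.

The function $J$ has finitely many jumps on bounded intervals. It jumps up only while $x\in\mathcal B$, and down only while $x\in\mathcal A$. The number of downward jumps in $[0,t]$ differs from $\mathcal N_t$ by at most one. Integration by parts therefore gives

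$$\Big|\int_0^tJ(s)\,\nabla\psi(x(s))\cdot\dot x(s)\,ds-\mathcal N_t\Big|\le2 .$$

By stationarity, $\nu_\varepsilon$ exists and equals $\mathrm E^{\rm eq}[\nabla\psi(x(0))\cdot\dot x(0)\,J(0)]$.

For initial data as in Theorem 3, the probability that $J(0)=1$ tends to $\mathrm P(v_1+N<0)$. The result now follows from (6) and (8), neither of which uses (3). $\square$

PROOF OF THEOREM 3. Put $g(x)=A_0x-\nabla U(x)$. This function is Lipschitz, vanishes at the origin, and satisfies

$$|g(x)-g(x')|\le C(|x|+|x'|)\,|x-x'|. \tag{20}$$

By (4), $x=\sqrt\varepsilon\,Y_\varepsilon+\chi_0*g(x)$. Here $Y_\varepsilon$ solves the linear equation in (i), but with initial position $y_\varepsilon$ and with $\varepsilon^{-1/2}$ times the added force included.

Lemma 3 gives $|\chi_0(t)|+|\dot\chi_0(t)|\le Ce^{\lambda t}$, and hence $\sup_te^{-\lambda t}|Y_\varepsilon(t)-Y(t)|\to0$. Moreover, $\chi_0*F=\dot\chi_0*B$, and $\int_0^\infty e^{-\lambda t}|B(t)|\,dt<\infty$ a.s. Since $y_1=0$, Lemma 3 and dominated convergence give

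$$e^{-\lambda t}Y(t)\longrightarrow c_0\Theta e_1\qquad\text{a.s. as }t\to\infty ,$$

where $e_1$ is the first basis vector. We fix a realization for which this holds; constants below may depend on it.

Put $x^\varepsilon(t)=x(t_\varepsilon+t)$ and $f^\varepsilon(t)=\sqrt\varepsilon\,Y_\varepsilon(t_\varepsilon+t)$, both extended by zero for $t<-t_\varepsilon$. Then

$$x^\varepsilon(t)=f^\varepsilon(t)+\int_{-\infty}^t\chi_0(t-s)\,g(x^\varepsilon(s))\,ds .$$

The functions $e^{-\lambda t}f^\varepsilon(t)$ are bounded by some $M_0$, and converge locally uniformly to $c_0\Theta e_1$. By (20), the function $m_\varepsilon(t)=e^{-\lambda t}|x^\varepsilon(t)|$ satisfies

$$m_\varepsilon(t)\le M_0+C\int_{-\infty}^te^{\lambda s}m_\varepsilon(s)^2\,ds .$$

So $m_\varepsilon\le2M_0$ on a half-line $(-\infty,t_0]$ that does not depend on $\varepsilon$. As $g$ is Lipschitz, Gronwall's inequality then bounds $m_\varepsilon$ on every $(-\infty,T]$, uniformly in $\varepsilon$. In particular, $x-\sqrt\varepsilon Y_\varepsilon=O(\varepsilon)$ on bounded intervals, which proves (i).

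Define $\gamma$ by

$$\gamma(t)=c_0\Theta e^{\lambda t}e_1+\int_{-\infty}^t\chi_0(t-s)\,g(\gamma(s))\,ds. \tag{21}$$

By (20), the right side is a contraction on a ball for the norm $\sup_{t\le t_0}e^{-\lambda t}|\gamma(t)|$, provided $t_0$ is negative enough. The fixed point extends to $\mathbb R$ because $g$ is Lipschitz.

For $t\le T$, the difference $\delta(t)=e^{-\lambda t}|x^\varepsilon(t)-\gamma(t)|$ satisfies

$$\delta(t)\le|e^{-\lambda t}f^\varepsilon(t)-c_0\Theta e_1|+C_T\int_{-\infty}^te^{\lambda s}\delta(s)\,ds .$$

By Gronwall's inequality and dominated convergence, $\delta\to0$ locally uniformly. Since $\delta$ is bounded on $(-\infty,T]$, the convergence in (ii) follows.

Finally, (21) gives $\gamma(t)=c_0\Theta e^{\lambda t}e_1+O(e^{2\lambda t})$ and $\dot\gamma(t)=O(e^{\lambda t})$ as $t\to-\infty$. By (2), $e^{\lambda t}e_1$ solves the homogeneous linear equation with memory extending to $-\infty$. Hence $\gamma$ solves (22) below with $t_0=-\infty$. If $\Theta\ne0$, Lemma 4 applies. The sign of $\gamma_1$ near $-\infty$ is that of $\Theta$, and this identifies the well. $\square$

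The stationarity of (1) in equilibrium is classical; see Zwanzig [23]. We include a proof of the form used above.

LEMMA 2. *Under $\mathrm P^{\rm eq}$, the process $(x,\dot x)$ is stationary. So is $(x,\dot x,Q)$, with $Q$ as in* (18).

PROOF. First let $\mu=\sum_ic_i\delta_{p_i}$ be finitely supported. Consider the diffusion

$$dx=v\,dt,\qquad dv=\Big(-\nabla U(x)+\sum_i\sqrt{c_i}\,z_i\Big)dt,$$

$$dz_i=-(p_iz_i+\sqrt{c_i}\,v)\,dt+\sqrt{2\varepsilon p_i}\,dW_i ,$$

where the $W_i$ are independent Brownian motions. Its coefficients are Lipschitz, and the density proportional to $\exp\{-(U+|v|^2/2+|z|^2/2)/\varepsilon\}$ is invariant. Start it from this density and solve for the $z_i$. The result is (1) under $\mathrm P^{\rm eq}$.

In general, take finitely supported measures $\mu_j$ such that $(1+p)^{-1}\mu_j\to(1+p)^{-1}\mu$ weakly. Then $\int_0^tK_j\to\int_0^tK$ locally uniformly. The covariances of the integrated noises $B_j$ converge, and $\mathrm E|B_j(t)|^2\le Ct$ for $t\le1$. So $B_j\Longrightarrow B$ in $C[0,\infty)$. By Gronwall's inequality, $(x,\dot x)$ depends continuously on $B$ and $\int_0^\cdot K$. Stationarity therefore passes to the limit.

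For the second assertion, approximate $\tilde\mu$ and $\mu-\tilde\mu$ separately, keeping the first approximation in $(0,p_0]$. In the finite system, $\sqrt\varepsilon\tilde F-\tilde K*\dot x$ is a partial sum of the terms $\sqrt{c_i}z_i$, so it is jointly stationary with $(x,v)$. It converges jointly with them. $\square$

LEMMA 3. (a) *The functions $\chi_a$ and $\dot\chi_a$ are integrable, continuous and vanish at infinity, and $\int_0^\infty\chi_a=A^{-1}$.*

(b) *For some $c_0>0$,*

$$\chi_0(t)=c_0e^{\lambda t}e_1e_1^\top+O(e^{\lambda t/2}),\qquad\dot\chi_0(t)=c_0\lambda e^{\lambda t}e_1e_1^\top+O(e^{\lambda t/2}).$$

PROOF. After diagonalization, it suffices to study the scalar function $\chi$ with Laplace transform $1/D(s)$, where

$$D(s)=s^2+q+\int\frac{s}{s+p}\,\mu(dp)$$

and $q$ is an eigenvalue of $A$ or $A_0$. The function $D$ is continuous on $\operatorname{Re}s\ge0$, and $D(s)=s^2+o(|s|)$ at infinity there. For nonreal $s$ in this half-plane,

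$$\operatorname{Im}D(s)=\operatorname{Im}s\,\Big(2\operatorname{Re}s+\int\frac{p\,\mu(dp)}{|s+p|^2}\Big)\ne0 .$$

On $[0,\infty)$, $D$ increases from $q$ to infinity, with positive derivative on $(0,\infty)$. So $D$ has no zero in the half-plane if $q>0$. If $q=-\omega^2$, it has only the simple zero $\lambda$.

Let $q>0$. The function $s/((s+p)(s+1))$ is the Laplace transform of a function of $L^1$ norm at most $2\min(1,1/p)$. Hence $D(s)=(s+1)^2(1+\hat m(s))$ for some $m\in L^1(0,\infty)$.

The Paley–Wiener theorem ([11], Chapter 2, Theorem 4.1) states that if $1+\hat m$ has no zero in $\operatorname{Re}s\ge0$, then $1/(1+\hat m)=1+\hat\varrho$ for some $\varrho\in L^1(0,\infty)$. Thus $\chi=\chi_1+\varrho*\chi_1$, where $\chi_1(t)=te^{-t}$. Since also $\int\chi=1/D(0)=1/q$, this proves (a) and handles the stable coordinates in (b).

Let $q=-\omega^2$. The transforms $1/D(s)$ of $\chi$ and $s/D(s)-1/s$ of $\dot\chi-1$ are both $O(|s|^{-2})$ at infinity. Move the contour in the inversion formula to $\operatorname{Re}s=\lambda/2$. The residues at $\lambda$ give (b), with $c_0=1/D'(\lambda)$. $\square$

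LEMMA 4. *Let $\gamma$ solve*

$$\ddot\gamma(t)+\int_{t_0}^tK(t-s)\dot\gamma(s)\,ds+\nabla U(\gamma(t))=0,\qquad t>t_0. \tag{22}$$

*Suppose that one of the following holds:*

- *$t_0=0$ and $U(\gamma(0))+|\dot\gamma(0)|^2/2<0$;*
- *$t_0=-\infty$, both $\gamma$ and $\dot\gamma$ are $O(e^{\lambda t})$ at $-\infty$, and $\gamma$ does not vanish identically on any half-line $(-\infty,t]$.*

*Then $\gamma$ stays in one of $D_a$, $D_b$ and converges to the minimum in that set.*

PROOF. Put $z_p(t)=\int_{t_0}^te^{-p(t-s)}\dot\gamma(s)\,ds$. Then $\dot z_p=\dot\gamma-pz_p$, and the memory term in (22) is $\int z_p\,\mu(dp)$. Locally in time, $|z_p|\le C/(1+p)$. The energy

$$\mathcal E=\tfrac12|\dot\gamma|^2+U(\gamma)+\tfrac12\int|z_p|^2\,\mu(dp)$$

is therefore finite, and $\dot{\mathcal E}=-\int p|z_p|^2\,\mu(dp)$.

In the first case, $\mathcal E(0)<0$. In the second case, $\mathcal E(-\infty)=0$. If $\mathcal E(t)=0$ for some finite $t$, then some $z_p$ would vanish on $(-\infty,t]$. So would $\dot\gamma$ and $\gamma$, contrary to assumption. In both cases, then, $U(\gamma)\le\mathcal E<0$ at all times, and $\gamma$ stays in one component of $\{U<0\}$.

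It follows that $\gamma$ and $\dot\gamma$ are bounded. Hence $|z_p|\le C/(1+p)$ uniformly in time, and $\ddot\gamma$ is bounded. Since $\mathcal E$ is bounded below, $\int_0^\infty|z_p|^2dt<\infty$ for $\mu$-almost every $p$. For such $p$, the derivatives $\dot z_p$ and $\ddot z_p$ are bounded, so $z_p\to0$ and $\dot z_p\to0$. Thus $\dot\gamma\to0$, and the memory term tends to zero by dominated convergence.

Integrating (22) over $[t,t+1]$ now gives $\nabla U(\gamma(t))\to0$. Every limit point of $\gamma$ is a critical point in the chosen component, and there is only one. $\square$

TABLE 1

| Symbol | Meaning |
|---|---|
| $A_0$, $A$ | Hessians of $U$ at the saddle and at $a$ |
| $\chi_0$, $\chi_a$ | Response functions in (4) |
| $\lambda$, $k_\varepsilon$ | Root of (2); Grote–Hynes rate |
| $N$, $\Theta$ | $\int_0^\infty e^{-\lambda t}F_1(t)\,dt$; $v_1+N$ |
| $t_\varepsilon$ | $(2\lambda)^{-1}\log(1/\varepsilon)$ |
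| $\psi$, $\Phi$ | Cutoff and flux in (5) |
| $\kappa(R)$, $R$ | $\int(1+pR)^{-1}\mu(dp)$; window in (9) |
| $x^*$, $\tau^*$, $S_\varepsilon$ | Solution from $(a,0)$, its exit time, and $\mathrm P(\tau^*>\cdot)$ |
| $x^\theta$ | Interpolating path $x^*+\theta w$ |
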